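\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\E{\mathcal{E}}
\def\PP{\mathcal{P}}
\def\HH{\mathcal{H}}
\def\PG{\mathsf{P}}
\def\NN{\mathbf{N}}
\def\MM{\mathbf{M}}
\def\GG{\mathbf{G}}
\def\UU{\mathbf{U}}
\def\n{\mathfrak{n}}
\def\m{\mathfrak{m}}
\def\one{\mathbf{1}}
\def\ep{\varepsilon}
\def\<{\langle} \def\>{\rangle}

\newtheorem{theo}{\textsc{Theorem}}
\newtheorem{lem}[theo]{\textsc{Lemma}}
\newtheorem{propo}[theo]{\textsc{Proposition}}
\newtheorem{cor}[theo]{\textsc{Corollary}}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Local limit theorem for symmetric random walks on nilpotent-by-hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-1.0cm}

{\bf Abstract.} This paper deals with the local limit problem on a group $G$ having a finitely generated nilpotent normal subgroup $N$, of growth degree $D$, with non-elementary hyperbolic quotient. Suppose that $G$ acts on $H_1(N;\R)$ through a finite group. We prove that the transition probabilities of every symmetric, finitely supported, irreducible and aperiodic random walk on $G$ are asymptotic to $C \rho^n n^{-(3+D)/2}$. We also prove the converse: when the action is infinite, no such walk has this exponent. In particular, on the direct product of any non-elementary hyperbolic group with any finitely generated nilpotent group, the exponent does not depend on the symmetric walk. For direct products we obtain a two-sided estimate as well, without any hyperbolicity of the first factor.

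\section{Introduction and main results}

The large time behaviour of convolution powers is among the oldest subjects in the theory of random walks on groups. We start by fixing some vocabulary. Let $G$ be a finitely generated group with identity $e$. A probability measure $\mu$ on $G$ is called \emph{admissible} if it is symmetric and its support is a finite generating set. It is \emph{aperiodic} if $\mu^{*n}(e)>0$ for some odd $n$. Its spectral radius is $\rho=\lim \mu^{*2n}(e)^{1/2n}$. We write $A\lesssim B$ when $A\le CB$ with a constant $C$ depending only on the fixed data, and a subscript indicates a further dependence. The notation $A\asymp B$ stands for $A\lesssim B\lesssim A$, while $A\sim B$ means that $A/B\to1$.

An aperiodic $\mu$ satisfies a local limit theorem with exponent $\beta$ if, for some $C(g)>0$,
\begin{align}\label{LLT}
\mu^{*n}(g)\sim C(g)\,\rho^n\,n^{-\beta},\qquad \forall\, g\in G .
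\end{align}
We say that the exponent is \emph{universal} if \eqref{LLT} holds with the same $\beta$ for all admissible aperiodic $\mu$. Gerl \cite{Ge81} conjectured that $\beta$ depends on the group alone, and Cartwright \cite{C88,C89} disproved this on $\Z^d*\Z^d$, $d\ge5$. Thus universality can be lost in a free product. Whether it survives in a direct product is recorded as an open question in \cite{V17}. The same question arises for group extensions. We shall answer it for the groups built in this way from a hyperbolic group and a nilpotent one.

\subsection{Some known results about local limit theorems}

There are two large classes of groups with a universal exponent. On a group of polynomial growth of degree $D$ one has $\beta=D/2$, by Alexopoulos \cite{Al02}. On a non-elementary hyperbolic group one has $\beta=3/2$. This is due to Gou\"ezel \cite{Go14}, after \cite{L93} for free groups and \cite{GL13} for cocompact Fuchsian groups. Relatively hyperbolic groups, where the exponent may vary, are studied in \cite{D22,DPT}. The book \cite{W00} describes the earlier literature.

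Much less is known for products and extensions. If each step moves only one coordinate of a direct product, the exponents add up \cite{CS87}. For general steps, Vishnepolsky \cite{V17} treated the product of $\Z^d$ with a non-amenable group whose Cayley graph is a tree. Recently, Aggarwal, Elder and Rechnitzer \cite{AER26} found the exponent $2$ for particular presentations of some central extensions, such as the braid group $B_3$. Both works rest on algebraic equations for generating functions and on an abelian fibre. Neither feature is available for a general hyperbolic quotient and a nilpotent fibre. Moreover, the classical stability theorem of \cite{PS00} does not detect $\beta$ when $\rho<1$.

\subsection{Nilpotent-by-hyperbolic groups}

Except in Section \ref{S7}, we consider an exact sequence
\begin{align}\label{ext}
1\longrightarrow N\longrightarrow G\longrightarrow\Gamma\longrightarrow1,
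\end{align}
where $\Gamma$ is a non-elementary hyperbolic group and $N$ is a non-trivial finitely generated torsion-free nilpotent group. The image of $g\in G$ in $\Gamma$ is denoted by $\bar g$, and that of $\mu$ by $\bar\mu$. Since $N$ is amenable, $\mu$ and $\bar\mu$ have the same spectral radius $\rho<1$ by Kesten's theorem. We fix a word length $|\cdot|_N$ on $N$, with balls $B(r)$. The growth degree $D$ is defined by $\#B(r)\asymp r^D$, $r\ge1$.

Conjugation gives an action $\alpha$ of $\Gamma$ on $H_1(N;\R)=(N/[N,N])\otimes\R$. The relevant condition turns out to be
$$ \text{the group } \alpha(\Gamma)\subset GL(H_1(N;\R)) \text{ is finite.} \eqno(F) $$
It holds for direct products and for central extensions. It also allows the image of $G$ in ${\rm Out}(N)$ to be infinite, see Section \ref{S7}.

\subsection{Main results}

Our first result gives the exact asymptotics. No relation is assumed between the motion in $\Gamma$ and the motion in $N$.

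\begin{theo}\label{t1}
Let $G$ be as in \eqref{ext} and assume $(F)$. For every admissible aperiodic measure $\mu$ on $G$, there exists $c>0$ such that
\begin{align*}
\mu^{*n}(g)\sim c\,n^{-\frac D2}\,\bar\mu^{*n}(\bar g),\qquad\forall\,g\in G.
\end{align*}
Consequently, $G$ has the universal exponent $\beta=(3+D)/2$.
\end{theo}

The second result shows that $(F)$ cannot be weakened.

\begin{theo}\label{t2}
Let $G$ be as in \eqref{ext} and assume that $(F)$ fails. Then for every admissible aperiodic measure $\mu$ on $G$,
\begin{align*}
\sup_{g\in G}\mu^{*n}(g)=o\big(\rho^n\,n^{-\frac{3+D}2}\big).
\end{align*}
\end{theo}

\begin{remark}
$(1)$ A finitely generated virtually nilpotent kernel contains a torsion-free nilpotent characteristic subgroup of finite index. The quotient of $G$ by this subgroup is again hyperbolic, so such kernels are covered.

$(2)$ If $\mu$ is not aperiodic, $\mu*\mu$ is admissible and aperiodic on a subgroup of index two. Neither $D$ nor $(F)$ changes in passing to this subgroup, so both theorems apply to $\mu^{*2n}$.
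\end{remark}

Theorem \ref{t1} is a statement about loops. A loop of length $n$ in $\Gamma$ lifts to a path ending at some $Z_n\in N$, and we prove a central limit theorem for $Z_n$ (Theorem \ref{CLT}). The difficulty is that the walk is conditioned on an event of exponentially small probability. Two facts about $\Gamma$ overcome it. The first is the uniqueness of the ground state at the spectral radius (Section \ref{S3}), which takes the place of an ergodic theorem. The second is that the mean displacement in the fibre, given the endpoint in $\Gamma$, is negligible (Section \ref{S4}). The proof is completed in Section \ref{S5}. Theorem \ref{t2} is proved in Section \ref{S6}; we do not determine the true rate of decay in that case. Section \ref{S7} treats products with an arbitrary first factor and gives examples.

\section{Preliminaries}\label{S2}

\subsection{The ground state transform}

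It suffices to prove both theorems for $\mu*\mu$, which is admissible by aperiodicity. Indeed, the ratio $\mu^{*(2n+1)}(g)/\bar\mu^{*(2n+1)}(\bar g)$ is a convex combination of the corresponding ratios at time $2n$ and at the points $s^{-1}g$, $s\in{\rm supp}\,\mu$. So from now on $\mu$ is the convolution square of a symmetric measure.

Let $S$ be its support. Word lengths $|\cdot|$ on $G$ and $\Gamma$, the distance $d$ on $\Gamma$ and the Gromov products $(x|y)_z$ refer to $S$ and $\bar S$. For hyperbolic geometry we refer to \cite{GH90}. All functions are real, and operators are identified with their kernels. Put $q_n=\rho^{-n}\mu^{*n}$, $q=q_1$, and
\begin{align*}
Pf(x)=\sum_{s\in S}q(s)f(x\bar s)\quad\text{on }\ell^2(\Gamma),\qquad \PG f(g)=\sum_{s\in S}q(s)f(gs)\quad\text{on }\ell^2(G).
\end{align*}
Both operators are positive semi-definite, and $\|P\|=1$. We set
$$H=1-P,\qquad \E(f)=\<Hf,f\>,\qquad a_n=P^n(e,e)=\sum_{z\in N}q_n(z).$$

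A function $h$ on $\Gamma$ is called \emph{harmonic} if $Ph=h$. Fix a positive one (see \cite[\S 7]{W00}). It satisfies $h(x)\asymp h(x\bar s)$ for $s\in S$. Expanding the square gives the usual ground state formula
\begin{align}\label{gs}
\<(1-\PG)f,f\>=\frac12\sum_{g,s}q(s)\,h(\bar g)h(\bar g\bar s)\Big(\frac{f(g)}{h(\bar g)}-\frac{f(gs)}{h(\bar g\bar s)}\Big)^2 .
\end{align}
In particular $\PG\le1$. Writing $g'\in G$ as a word in $S$ and telescoping, we obtain
\begin{align}\label{gs2}
\sum_g h(\bar g)^2\Big(\frac{f(g)}{h(\bar g)}-\frac{f(gg')}{h(\bar g\bar g')}\Big)^2\lesssim_{g'}\<(1-\PG)f,f\>.
\end{align}

\subsection{Some properties of the Green function of $\Gamma$}

By \cite[Theorem 1.1]{Go14}, $P^n(e,x)\sim C(x)n^{-3/2}$ with $C(x)>0$. Let $\one_e$ be the indicator of $\{e\}$. Since $0\le P\le 1$, the spectral theorem gives, for $0\le j\le n/2$,
\begin{align}\label{sp}
\|P^n\one_e\|\asymp n^{-\frac34},\qquad \E(P^n\one_e)\lesssim n^{-\frac52},\qquad \|P^{n-j}\one_e-P^n\one_e\|\lesssim j\,n^{-\frac74}.
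\end{align}

For $0\le\eta\le\min\{1,\rho^{-1}-1\}$, consider the kernel $R_\eta=\sum_{n\ge0}(1+\eta)^{-n-1}P^n$. It equals $(H+\eta)^{-1}$ when $\eta>0$. We write $R=R_0$ and $R_\eta(x)=R_\eta(e,x)$. From $\sum_xR_\eta(x)^2=\sum_n(n+1)(1+\eta)^{-n-2}a_n$ we get
\begin{align}\label{div}
\sum_xR(x)^2=+\infty,\qquad \sum_xR_\eta(x)^2\lesssim\eta^{-\frac12}.
\end{align}

The following estimates are uniform in $\eta$ \cite[Section 2, Theorems 2.3 and 2.9]{Go14}. One always has $R_\eta(x,y)R_\eta(y,z)\lesssim R_\eta(x,z)$, which contains the Harnack inequality. Conversely, the Ancona inequality holds:
$$R_\eta(x,z)\lesssim_r R_\eta(x,y)\,R_\eta(y,z)\qquad\text{if }(x|z)_y\le r. \eqno(A)$$
Its strong form says that there exist $\gamma,l_0>0$ such that
$$\Big|\frac{R_\eta(x,y)R_\eta(x',y')}{R_\eta(x',y)R_\eta(x,y')}-1\Big|\lesssim {\rm e}^{-\gamma l} \eqno(SA)$$
whenever $d(x,y)+d(x',y')-d(x,x')-d(y,y')\ge2l\ge2l_0$.

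Finally, the Martin kernel $K_\xi(x)=\lim_{y\to\xi}R(x,y)/R(y)$ exists and is continuous in $\xi\in\partial\Gamma$. Every non-negative harmonic function equals $\int K_\xi\,{\rm d}\nu(\xi)$ for a unique finite positive measure $\nu$ on $\partial\Gamma$ (see \cite{Go14}, and \cite[Theorem 1.4]{DG21} for minimality).

We need two elementary lemmas. The first is an estimate of Agmon type.

\begin{lem}\label{agmon}
There exists $c>0$ such that $\sum_x {\rm e}^{2c\sqrt\eta|x|}R_\eta(x)^2\lesssim\eta^{-1/2}$.
\end{lem}

\begin{proof}
Let $f=R_\eta\one_e$ and $W(x)={\rm e}^{c\sqrt\eta\min\{|x|,k\}}-1$, where $c\le1$. Since $(H+\eta)f=\one_e$ and $W(e)=0$,
\begin{align*}
\eta\|Wf\|^2\le\<(H+\eta)Wf,Wf\>&=\frac12\sum_{x,y}P(x,y)f(x)f(y)\big(W(x)-W(y)\big)^2\\
&\lesssim c^2\eta\,\|(1+W)f\|^2 .
\end{align*}
For small $c$ this gives $\|(1+W)f\|\le2\|f\|$. Let $k\to\infty$ and use \eqref{div}.
\end{proof}

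\begin{lem}\label{anti}
Let $\eta>0$, $f,f'\in\ell^2(\Gamma)$ and $W=(f^2+f'^2)^{1/2}$. Then $\E(W)\le\E(f)+\E(f')$. Moreover, if $b(x,y)=-b(y,x)$,
\begin{align*}
\Big|\sum_{x,y}R_\eta(x,y)b(x,y)f(x)f'(y)\Big|^2\le\frac{\E(f)+\E(f')}{\eta^2}\sum_{x,y}R_\eta(x,y)b(x,y)^2\,W(x)W(y).
\end{align*}
\end{lem}

\begin{proof}
The first claim follows from $W(x)W(y)\ge f(x)f(y)+f'(x)f'(y)$. Write $(f,f')=W\cdot(\cos\vartheta,\sin\vartheta)$. By antisymmetry, the sum on the left is
$$\frac12\sum_{x,y}R_\eta(x,y)b(x,y)W(x)W(y)\sin(\vartheta(y)-\vartheta(x)).$$
Apply the Cauchy-Schwarz inequality and $\sin^2\le2(1-\cos)$. Since $\|R_\eta\|\le\eta^{-1}$ and $\eta^{-1}-R_\eta\le\eta^{-2}H$, we have
\begin{align*}
&\sum_{x,y}R_\eta(x,y)W(x)W(y)\big(1-\cos(\vartheta(y)-\vartheta(x))\big)\\
&\qquad=\<R_\eta W,W\>-\<R_\eta f,f\>-\<R_\eta f',f'\>\le\eta^{-2}\big(\E(f)+\E(f')\big).\qedhere
\end{align*}
\end{proof}

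\subsection{A priori estimates on $G$}

From now on $\beta=(3+D)/2$. The next lemma does not use $(F)$. Its proof is the averaging argument of Nash type (cf. \cite{HS93}), carried out along $N$ only.

\begin{lem}\label{nash}
For all $n\ge1$, $g\in G$ and $z\in N$,
\begin{gather*}
q_n(g)\le q_n(e)\lesssim n^{-\beta},\qquad |q_{n+1}(g)-q_n(g)|\lesssim n^{-\beta-1},\\
q_n(e)-q_n(z)\lesssim|z|_N^2\,n^{-\beta-1}.
\end{gather*}
\end{lem}

\begin{proof}
The functions $q_n$ and $q_n-q_{n+1}$ are positive definite, so their moduli are maximal at $e$. By the spectral theorem, $q_n(e)-q_{n+1}(e)\le\frac2n q_{\lfloor n/2\rfloor}(e)$.

Let $f=\PG^{n/2}\one_e$, which satisfies $f(g^{-1})=f(g)$. We use \eqref{gs2} for the generators of $N$, for which the factors $h$ cancel, and then the triangle inequality. This yields
\begin{align}\label{n1}
q_n(e)-q_n(z)=\frac12\|f(\cdot\,z)-f\|^2\lesssim|z|_N^2\,\<(1-\PG)f,f\>\lesssim\frac{|z|_N^2}{n}\,q_{\lfloor n/2\rfloor}(e).
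\end{align}
Average over $z\in B(\delta\sqrt n)$ and use $\sum_{z\in N}q_n(z)=a_n\lesssim n^{-3/2}$. For $M_n=n^\beta q_n(e)$ and $n\ge2$ we find
$$M_n\le C\delta^{-D}+C\delta^2M_{\lfloor n/2\rfloor}.$$
Choosing $C\delta^2=1/2$ shows that $M_n$ is bounded, and all the assertions follow.
\end{proof}

\section{The ground state of a hyperbolic group}\label{S3}

A sequence $(f_n)$ in $\ell^2(\Gamma)$ is called \emph{almost harmonic} if it is bounded and $\E(f_n)\to0$. We show in this section that all such sequences have the same local correlations.

\subsection{A uniqueness theorem}

\begin{theo}\label{uniq}
There exists a probability measure $m$ on $\partial\Gamma$ such that, for all Borel sets $E$,
\begin{align}\label{conf}
m(xE)=\int_EK_\xi(x^{-1})^2\,{\rm d}m(\xi),\qquad\forall\,x\in\Gamma .
\end{align}
Put $\phi=\int K_\xi\,{\rm d}m(\xi)$, and let $\Gamma_0$ be a subgroup of finite index in $\Gamma$. Then $m$ is ergodic under $\Gamma_0$. Moreover, every non-negative kernel $u(x,y)$ on $\Gamma\times\Gamma$ which is harmonic in each variable and invariant under the diagonal action of $\Gamma_0$ is a multiple of $\phi(x^{-1}y)$.
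\end{theo}

\begin{proof}
Let $u$ be such a kernel. We apply the Martin representation in $x$, which gives measures $\nu_y$. By uniqueness, $y\mapsto\nu_y(E)$ is harmonic for each $E$, so we may apply it again in $y$. The result is a positive bimeasure, and it extends to a finite measure $\nu$ on $\partial\Gamma\times\partial\Gamma$ \cite[Theorem 2.1.10]{BCR84}. Thus
$$u(x,y)=\iint K_\xi(x)K_\zeta(y)\,{\rm d}\nu(\xi,\zeta),$$
and $\nu$ is unique. Since $K_{x\xi}(xy)=K_\xi(y)/K_\xi(x^{-1})$, the invariance of $u$ means that
\begin{align}\label{conf2}
\nu(xE)=\iint_EK_\xi(x^{-1})K_\zeta(x^{-1})\,{\rm d}\nu(\xi,\zeta),\qquad\forall\,x\in\Gamma_0 .
\end{align}

We first show that $\nu$ is carried by the diagonal. Given $r>0$, let $E_x$ be the set of pairs $(\xi,\zeta)$ for which $(\xi|\zeta)_e$, $(\xi|x^{-1})_e$ and $(\zeta|x^{-1})_e$ are at most $r$. If $(\xi,\zeta)\in xE_x$, then $x$ is within bounded distance of the centre of the triangle $(e,\xi,\zeta)$. So the sets $xE_x$ have bounded overlap. As $K_\xi(x^{-1})\gtrsim R(x)$, \eqref{conf2} gives
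\begin{align}\label{offd}
\iint\sum_{x\in\Gamma_0}R(x)^2\,\one_{E_x}\,{\rm d}\nu\lesssim\sum_{x\in\Gamma_0}\nu(xE_x)<+\infty .
\end{align}
On the other hand, $\sum_{x\in\Gamma_0}R(x)^2=+\infty$ by \eqref{div} and the Harnack inequality. Consider the boundary points such that this sum diverges over each of their neighbourhoods in $\Gamma\cup\partial\Gamma$. They form a non-empty set by compactness, and a $\Gamma_0$-invariant one by the Harnack inequality. Hence there are infinitely many of them. Given $\xi\ne\zeta$, we may pick one distinct from both. It follows that the integrand in \eqref{offd} is infinite at $(\xi,\zeta)$ when $r$ is a large integer. Therefore $\nu$ vanishes off the diagonal.

We now regard $\nu$ as a measure on $\partial\Gamma$ which satisfies \eqref{conf} for $x\in\Gamma_0$. Call such a measure conformal. What follows is Sullivan's shadow argument (cf. \cite{Co93}). Assume $\nu\neq0$ and let $O(x)=\{\xi;\,(e|\xi)_x\le r\}$. On $x^{-1}O(x)$ we have $K_\xi(x^{-1})\asymp_rR(x)$ by $(A)$. The complement of $x^{-1}O(x)$ has small diameter for large $r$, uniformly in $x$. Also $\nu$ has full support, since $\Gamma_0$ acts minimally. Hence, for large $r$,
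\begin{align}\label{shadow}
\nu(O(x))\asymp_{r,\nu}R(x)^2,\qquad\forall\,x\in\Gamma_0 .
\end{align}
Let $\Gamma_0$ be $l$-dense in $\Gamma$. For large $r$, the sets $O(x)$ with $x\in\Gamma_0$ and $\big||x|-k\big|\le l$ cover $\partial\Gamma$ with bounded overlap, and their diameters tend to $0$ as $k\to\infty$. So if $\nu'$ is another non-zero conformal measure, \eqref{shadow} gives $\nu'(E)\lesssim\nu(U)$ for every compact $E$ and open $U\supset E$. Thus $\nu'\ll\nu$.

The restriction of $\nu$ to an invariant set is conformal, so $\nu$ is ergodic. The density ${\rm d}\nu'/{\rm d}\nu$ is invariant, hence constant. Therefore conformal measures are unique up to a factor.

It remains to exhibit one non-zero kernel $u$ for $\Gamma_0=\Gamma$. The kernel $\lim_n P^n(x,y)/a_n$ will do, because $a_{n+1}\sim a_n$.
\end{proof}

\subsection{Consequences of Theorem \ref{uniq}}

We fix a large $r$ in the definition of $O(x)$. By \eqref{shadow} and the covering property,
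\begin{align}\label{sph}
m(O(x))\asymp R(x)^2,\qquad \sum_{|x|=k}R(x)^2\asymp1 .
\end{align}
Given $x$ and $\xi$, let $y$ be a point of a geodesic $[e,x]$ near the centre of $(e,x,\xi)$. Then $\xi\in O(y)$, and $K_\xi(x)\asymp R(x)/R(y)^2$ by $(A)$. Summing over the $1+|x|$ possible points $y$, we obtain
\begin{align}\label{phi}
\phi(x)\lesssim(1+|x|)\,R(x).
\end{align}

\begin{cor}\label{aver}
Let $(f_n)$ and $(f'_n)$ be almost harmonic, and let $\Gamma_0$ have finite index $I$ in $\Gamma$. Let $T$ be a $\Gamma_0$-invariant kernel with $|T(x,y)|\le\sum_kc_kP^k(x,y)$, where $c_k\ge0$ and $\sum c_k<+\infty$. Then $\<Tf_n',f_n\>-\omega(T)\<f_n',f_n\>\to0$, where
$$\omega(T)=\frac1I\sum_{x\in\Gamma_0\backslash\Gamma}\ \sum_{y\in\Gamma}T(x,y)\,\phi(x^{-1}y).$$
\end{cor}

\begin{proof}
Since $\E(f^\pm)\le\E(f)$, we may assume $f_n,f_n'\ge0$. The kernels
$$u_n(x,y)=\sum_{z\in\Gamma_0}f_n(zx)f_n'(zy)$$
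are bounded, non-negative and $\Gamma_0$-invariant. As $\|Hf_n\|+\|Hf_n'\|\to0$, each of their pointwise limit points is harmonic in both variables. By Theorem \ref{uniq} it is a multiple of $\phi(x^{-1}y)$. The identity $\sum_{x\in\Gamma_0\backslash\Gamma}u_n(x,x)=\<f_n',f_n\>$ identifies the factor, so
$$u_n(x,y)-I^{-1}\phi(x^{-1}y)\<f_n',f_n\>\to0.$$
This settles the part of $T$ where $d(x,y)\le l$. The rest of $T$ is dominated by $\sum_{k>l}c_kP^k$. It contributes $O(\sum_{k>l}c_k)$ to both terms, since $\|P\|=1$ and $P\phi=\phi$.
\end{proof}

\section{Proof of Theorem \ref{t1}: the mean displacement}\label{S4}

In this section and the next one, we assume $(F)$.

\subsection{Coordinates in the fibre}

Let $\NN$ be the real Malcev completion of $N$. Denote by $\NN_k$ its lower central series and by $\n=\n_1\supset\n_2\supset\cdots$ the Lie algebras, so that $\n/\n_2=H_1(N;\R)$. Let $\GG$ be the quotient of $\NN\rtimes G$ in which the two copies of $N$ are identified. It contains $G$ and $\NN$, and $\GG/\NN=\Gamma$. The action of $\GG$ on each $\NN_k/\NN_{k+1}$ is determined by its action on $\NN/\NN_2$. So it factors through the finite group $F=\alpha(\Gamma)$.

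\begin{lem}\label{section}
There exists a section $\sigma:\Gamma\to\GG$ with $\sigma(e)=e$ such that

{\rm (i)} the elements $\sigma(x)^{-1}\sigma(y)$, $d(x,y)=1$, lie in a compact set;

{\rm (ii)} the elements $\sigma(xy)^{-1}\sigma(x)\sigma(y)$, $x,y\in\Gamma$, are bounded modulo $\NN_2$.
\end{lem}

\begin{proof}
For a hyperbolic group, every class of degree two with values in a bounded Banach module has a bounded representative (Mineyev \cite{M01}; see also \cite{NR97}). This gives a section into $\GG/\NN_2$ satisfying (ii), and hence (i).

Suppose that a section $\sigma$ into $\GG/\NN_k$ satisfies (i). We lift it to $\GG/\NN_{k+1}$ by an argument familiar from $\ell^\infty$-cohomology \cite{Gs98}. Put $W=\NN_k/\NN_{k+1}$, and take any lift $\sigma'$ with $\sigma'(e)=e$. For each edge $(x,y)$ of the Cayley graph, choose a lift $\tau(x,y)=\tau(y,x)^{-1}$ of $\sigma(x)^{-1}\sigma(y)$ in a fixed compact set. Then
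$$b(x,y)=\sigma'(x)\,\tau(x,y)\,\sigma'(y)^{-1}\in W$$
is antisymmetric. Its sum along a closed path is a conjugate of the product of the $\tau$'s, so it is bounded on closed paths of bounded length. By the linear isoperimetric inequality, each coordinate $b_i$ of $b$ has a sum of modulus at most $Cl$ along any closed path of length $l$.

Let $\chi_i(x)$ be the infimum, over the paths from $e$ to $x$, of $C$ times the length plus the sum of $b_i$. It is finite, $\chi_i(e)=0$, and $|\chi_i(x)+b_i(x,y)-\chi_i(y)|\le C$. Hence $x\mapsto\chi(x)\sigma'(x)$ satisfies (i). The lemma follows by induction on $k$.
\end{proof}

The increments of the walk will be recorded in a nilpotent group of affine maps of $\NN$. Let $\UU$ be the group of automorphisms of $\NN$ acting trivially on $\NN/\NN_2$. It is unipotent, hence connected, simply connected and nilpotent. Its finite extension $\UU\cdot{\rm Ad}(\GG)$ therefore splits, and we may view $F$ as a subgroup of ${\rm Aut}(\NN)$.

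Set $\MM=\NN\rtimes\UU$, where $\NN$ acts by left translations. Its Lie algebra $\m$ has the filtration $\m_k=\n_k\oplus\mathfrak u_k$, where $\mathfrak u_k$ consists of the derivations mapping $\n$ into $\n_{k+1}$. One has $[\m_k,\m_l]\subset\m_{k+l}$. We identify $\MM$ with $\m$ by the exponential map, so that $F$ acts linearly on it by conjugation.

Choose an $F$-invariant complement $V_k$ of $\m_{k+1}$ in $\m_k$, which is the sum of a subspace of $\n_k$ and a subspace of $\mathfrak u_k$. Choose also an $F$-invariant Euclidean norm. For $z=\sum z^{(k)}$ with $z^{(k)}\in V_k$, put
\begin{align*}
\Lambda_\ep z=\sum_k\ep^kz^{(k)},\qquad\|z\|=\max_k|z^{(k)}|^{1/k},\qquad z*_\ep z'=\Lambda_\ep\big(\Lambda_\ep^{-1}z\cdot\Lambda_\ep^{-1}z'\big).
\end{align*}
We recall some standard facts \cite{Gu73,P83}. The map $z\mapsto z^{(1)}$ is a homomorphism. The law $*_\ep$ is polynomial in $(\ep,z,z')$, it extends to a group law for $\ep=0$, and Lebesgue measure is invariant for all these laws. The group $(\n,*_0)$ is the Carnot group associated with $\NN$, and its homogeneous dimension is $D$. A product of $k$ elements of a fixed compact subset of $\MM$ satisfies $\|z\|\lesssim k$. Finally, $|z|_N\lesssim1+\|z\|$ for $z\in N$.

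For $x\in\Gamma$ and $g\in G$, define an affine map of $\NN$ and an element of $\MM$ by
\begin{align*}
\widehat\Theta(x,g):\ z\longmapsto g\,z\,\sigma(x\bar g)^{-1}\sigma(x),\qquad\qquad \Theta(x,g)=\alpha_x\circ\widehat\Theta(x,g)\circ\alpha_{x\bar g}^{-1}.
\end{align*}
A direct computation gives
\begin{align}\label{coc}
\Theta(x,gg')=\Theta(x,g)\,\Theta(x\bar g,g'),\qquad\qquad\Theta(e,z)=z\quad(z\in N).
\end{align}
By Lemma \ref{section}(i), $\Theta(x,s)$ is bounded for $s\in S$. Hence $\|\Theta(x,g)\|\lesssim|g|$.

Next, $\widehat\Theta(e,g)^{-1}\widehat\Theta(x,g)$ is the right translation by $\sigma(x\bar g)^{-1}\sigma(x)\sigma(\bar g)$, which depends only on $x$ and $\bar g$. Right translations by elements of $\NN_2$ belong to $\m_2$. So we can write
\begin{align}\label{defect}
\Theta(x,g)=\alpha_x\big(\Theta(e,g)\big)\cdot\Omega(x,\bar g),\qquad|\Omega(x,y)^{(1)}|\lesssim1,\qquad\|\Omega(x,y)\|\lesssim|y| .
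\end{align}
The first bound is Lemma \ref{section}(ii), and the second follows by taking for $g$ a shortest lift of $y$. In particular, $\theta=\Theta^{(1)}$ is additive along paths, and
\begin{align}\label{defect1}
\theta(x,g)=\alpha_x\theta(e,g)+O(1).
\end{align}

\subsection{First and second moments of $\theta$}

In the spirit of \cite{KV86}, we observe the walk at a geometric time. For $\eta>0$, put $\kappa_\eta=\sum_{n\ge0}\eta(1+\eta)^{-n-1}q_n$. We write $\sum'$ for a sum over all $g$ with $x\bar g=y$. Thus $\sum'\kappa_\eta(g)=\eta R_\eta(x,y)$, and for every $p\ge0$,
\begin{align}\label{dom}
\sum\nolimits'\kappa_\eta(g)(1+|g|)^p\le\sum_n\eta(1+\eta)^{-n-1}(1+n)^p\,P^n(x,y).
\end{align}
This justifies all the sums below, as well as the use of Corollary \ref{aver} with $\Gamma_0=\ker\alpha$. Define
\begin{gather*}
\Psi_\eta(x,y)=\frac{\sum'\kappa_\eta(g)\,\theta(x,g)}{\eta R_\eta(x,y)},\qquad\psi_\eta(x)=\Psi_\eta(e,x),\\
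\Sigma_\eta(x,y)=\sum\nolimits'\kappa_\eta(g)\,|\theta(x,g)|^2 .
\end{gather*}
The function $\Psi_\eta$ is antisymmetric, and by \eqref{defect1},
\begin{align}\label{Psi}
\Psi_\eta(x,xy)=\alpha_x\psi_\eta(y)+O(1).
\end{align}

Let $A(x,y)=\sum'q(g)\theta(x,g)$, with coordinates $A_i$ in an orthonormal basis of $V_1$. Let $A'(x,y)=\sum'q(g)|\theta(x,g)|^2$. These kernels are bounded and vanish for $d(x,y)>1$, and $A_i^*=-A_i$. By additivity of $\theta$,
\begin{align}\label{RAR}
\Psi_\eta(x,y)=\frac{(R_\eta AR_\eta)(x,y)}{R_\eta(x,y)},\qquad \Sigma_\eta=\eta R_\eta A'R_\eta+2\eta\sum_iR_\eta A_iR_\eta A_iR_\eta .
\end{align}
The last sum is negative semi-definite, and $\Sigma_\eta$ is symmetric with non-negative entries. Therefore
\begin{align}\label{Sig}
\|\Sigma_\eta\|\lesssim\eta^{-1}.
\end{align}

Consider the positive semi-definite matrices
$$Q_\eta=\frac{\eta}{\#F}\sum_{a\in F}\sum_{g\in G}\kappa_\eta(g)\,\phi(\bar g)\ a\theta(e,g)\otimes a\theta(e,g).$$
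The trace of $Q_\eta$ is $\eta\,\omega(T)$, where $T(x,y)=\sum'\kappa_\eta(g)|\theta(e,g)|^2$. Corollary \ref{aver} shows that $\omega(T)\le\|T\|$, and $\|T\|\lesssim\eta^{-1}$ by \eqref{defect1} and \eqref{Sig}. So $Q_\eta$ is bounded as $\eta\to0$.

\begin{lem}\label{quasi}
Uniformly in $\eta$, the function $\Psi_\eta$ is Lipschitz in each variable, and
\begin{align}\label{qa}
|\Psi_\eta(x,y)+\Psi_\eta(y,z)-\Psi_\eta(x,z)|\lesssim1
\end{align}
whenever $y$ is within distance $1$ of a point $y'$ of a geodesic $[x,z]$.
\end{lem}

\begin{proof}
For $a,b\in\Gamma$ with $d(a,b)\le1$, set
$$c_{xy}=\frac{R_\eta(x,a)R_\eta(a,y)}{R_\eta(x,y)},\qquad k_x=\frac{R_\eta(x,b)}{R_\eta(x,a)} .$$
Since $A$ is antisymmetric, \eqref{RAR} becomes $\Psi_\eta(x,y)=\frac12\sum_{a,b}A(a,b)\,c_{xy}(k_y-k_x)$. By $(SA)$ and the Harnack inequality,
\begin{align}\label{hold}
|k_y-k_x|\lesssim{\rm e}^{-\gamma(x|y)_a}.
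\end{align}
If $d(x,y)\le1$, this and \eqref{sph} give $|\Psi_\eta(x,y)|\lesssim\sum_aR(x,a)^2{\rm e}^{-\gamma d(x,a)}\lesssim1$. So the Lipschitz property will follow from \eqref{qa}.

To prove \eqref{qa}, we have to sum over $(a,b)$ the modulus of
$$J=(c_{xy}-c_{xz})(k_y-k_x)+(c_{yz}-c_{xz})(k_z-k_y).$$
Let $a'$ be a point of $[x,z]$ nearest to $a$, and put $i=d(a,a')$, $j=d(a',y')$. By symmetry we may assume $a'\in[x,y']$. By hyperbolicity, $d(a,v)\ge i+d(a',v)-C$ for $v\in\{x,y,z\}$. Hence $(A)$ shows that $c_{xy}$, $c_{yz}$ and $c_{xz}$ are all $\lesssim R(a,a')^2$. We also get
\begin{gather*}
(x|y)_a\ge i-C,\qquad(y|z)_a\ge i+j-C,\\
d(a,y)+d(x,z)-d(a,x)-d(y,z)\ge2j-C .
\end{gather*}
The last inequality and $(SA)$ give $|c_{xy}-c_{xz}|\lesssim R(a,a')^2{\rm e}^{-\gamma j}$. Together with \eqref{hold}, this yields $|J|\lesssim R(a,a')^2{\rm e}^{-\gamma(i+j)}$. The sum over $a$ is bounded, by \eqref{sph}.
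\end{proof}

By compactness we can fix, once and for all, a sequence $\eta\to0$ along which $Q_\eta\to Q$ and $\psi_\eta\to\psi$ pointwise. All limits in $\eta$ are taken along this sequence.

\subsection{A law of large numbers}

The Lipschitz bound would only show that the quantity below is bounded. The gain comes from the ergodicity of $m$ and the symmetry $x\mapsto x^{-1}$.

\begin{propo}\label{small}
We have $\Delta_\eta:=\eta^2\sum_xR_\eta(x)\,\phi(x)\,|\psi_\eta(x)|^2\longrightarrow0$.
\end{propo}

\begin{proof}
By \eqref{Psi} and Lemma \ref{quasi}, the functions $\psi_\eta$ and $\psi$ are Lipschitz and satisfy, with uniform constants,
\begin{gather}
\psi(xy)=\alpha_x\psi(y)+O(1+|x|),\qquad\psi(x^{-1})=-\alpha_x^{-1}\psi(x)+O(1),\label{p1}\\
\psi(xy)=\psi(x)+\alpha_x\psi(y)+O(1)\qquad\text{if }|xy|=|x|+|y|.\label{p2}
\end{gather}

Choose measurably a geodesic ray $(\xi_k)$ from $e$ to each $\xi\in\partial\Gamma$, and let $v_k(\xi)=\psi(\xi_k)/k$. These functions are uniformly bounded. Let $v$ be a weak limit point in $L^2(m)$. Since $d((x\xi)_k,x\xi_k)\lesssim1+|x|$, \eqref{p1} gives $v(x\xi)=\alpha_xv(\xi)$. As $m$ is ergodic under $\ker\alpha$, $v$ is a constant vector, fixed by $F$.

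Let $\delta>0$. By Mazur's lemma, there is a convex combination $\tilde v$ of finitely many $v_k$, all with $k\ge1/\delta$, such that $\|\tilde v-v\|_{L^1(m)}\le\delta$. By \eqref{p2},
$$\psi(\xi_{i+k})-\psi(\xi_i)=k\,\alpha_{\xi_i}v_k(\xi_i^{-1}\xi)+O(1).$$
We sum over $0\le i<n$, divide by $k$ and take the convex combination. This gives
\begin{align}\label{birk}
\psi(\xi_n)-nv=\sum_{i<n}\alpha_{\xi_i}\big(\tilde v(\xi_i^{-1}\xi)-v\big)+O(\delta n)+O_\delta(1).
\end{align}
By \eqref{conf} and \eqref{sph}, for any Borel set $E$,
$$m\{\xi;\,\xi_i^{-1}\xi\in E\}\le\sum_{|x|=i}m\big(xE\cap O(x)\big)\lesssim\sum_{|x|=i}R(x)^2m(E)\lesssim m(E).$$
So the right-hand side of \eqref{birk} is $O(\delta n)+O_\delta(1)$ in $L^1(m)$. Hence $v_n\to v$ in $L^1(m)$.

For $|x|=n$ and $\xi\in O(x)$ we have $d(\xi_n,x)\lesssim1$. By \eqref{sph}, it follows that
\begin{align}\label{lln}
\sum_{|x|=n}R(x)^2\,\Big|\frac{\psi(x)}n-v\Big|\longrightarrow0 .
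\end{align}
Changing $x$ into $x^{-1}$ and using \eqref{p1}, we see that \eqref{lln} also holds with $-v$ in place of $v$. Since $\sum_{|x|=n}R(x)^2\gtrsim1$, we conclude that $v=0$.

Cut a geodesic $[e,x]$ into pieces of a large fixed length and apply \eqref{p2}. For any $\delta>0$ we get $|\psi_\eta(x)-\psi(x)|\le\delta|x|+C$, as soon as $\eta$ is small. For such $\eta$, \eqref{lln} and $|\psi(x)|\lesssim|x|$ imply
$$\Big(\sum_{|x|=k}R(x)^2|\psi_\eta(x)|^4\Big)^{\frac12}\le C\delta^2k^2+C_\delta,\qquad\forall\,k\ge0 .$$
Put $r_k^2=\sum_{|x|=k}R_\eta(x)^2$. Lemma \ref{agmon} and the Cauchy-Schwarz inequality give $\sum_k(1+k)^pr_k\lesssim\eta^{-(p+1)/2}$ for $p=1,3$. Using \eqref{phi}, we obtain
$$\Delta_\eta\lesssim\eta^2\sum_k(1+k)\,r_k\,(\delta^2k^2+C_\delta)\lesssim\delta^2+C_\delta\,\eta .$$
As $\delta$ is arbitrary, the proposition is proved.
\end{proof}

\section{Proof of Theorem \ref{t1}: limit theorems for bridges}\label{S5}

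Choose a basis of $\m$ adapted to the spaces $V_k$ and extending the basis of $V_1$. Let $X^\ep_i$ be the corresponding left-invariant vector fields for $*_\ep$, and $X_i=X_i^0$. Put $L=\frac12\sum Q_{ij}X_iX_j$, the sum running over the basis of $V_1$. Let $Y_t$ be the diffusion on $(\m,*_0)$ with generator $L$, started at $0$.

At this stage $Q$ may be degenerate. In any case $Y_t$ has moments of all orders. So the symmetric semigroup ${\rm e}^{tL}u(y)=\mathbb E\,u(y*_0Y_t)$ acts on the Schwartz space $\mathcal S(\m)$, with locally bounded orbits.

\subsection{Homogenization at the bottom of the spectrum}

For $0<\ep\le1$, the formula $T_\ep(z)u(y)=u(y*_\ep\Lambda_\ep z)$ defines an orthogonal representation of $\MM$ on $L^2(\m)$. Here $T_\ep(z)$ is the flow at time one of a divergence-free vector field, and $X_i^\ep-X_i=O(\ep)$ on $\mathcal S(\m)$. Thus Taylor's formula gives in $L^2(\m)$, uniformly for $u$ in a bounded subset of $\mathcal S(\m)$,
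\begin{align}\label{taylor}
T_\ep(z)u-u={}&\ep\sum_iz_i^{(1)}X_i^\ep u+\ep^2\sum_lz_l^{(2)}X_lu\nonumber\\
&+\frac{\ep^2}2\sum_{i,j}z_i^{(1)}z_j^{(1)}X_iX_ju+O\big(\ep^3(1+|z|)^3\big).
\end{align}

By \eqref{coc}, $U_gf(x)=T_\ep(\Theta(x,g))f(x\bar g)$ is an orthogonal representation of $G$ on $\ell^2(\Gamma;L^2(\m))$. Put $\PP_\ep=\sum_sq(s)U_s\ge0$. Exactly as in \eqref{gs},
\begin{align*}
\<(1-\PP_\ep)f,f\>=\frac12\sum_{x,s}q(s)\,h(x)h(x\bar s)\,\Big\|\frac{f(x)}{h(x)}-T_\ep(\Theta(x,s))\frac{f(x\bar s)}{h(x\bar s)}\Big\|^2 .
\end{align*}
The same formula without $T_\ep$ represents $\E$. For $u$ in a bounded subset of $\mathcal S(\m)$, we have $\|T_\ep(\Theta(x,s))^{\pm1}u-u\|\lesssim\ep$. So the triangle inequality gives
\begin{align}
\<(1-\PP_\ep)(w\otimes u),w\otimes u\>&\lesssim\E(w)+\ep^2\|w\|^2,\label{en1}\\
\E(f^u)&\lesssim\<(1-\PP_\ep)f,f\>+\ep^2\|f\|^2,\label{en2}
\end{align}
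where $f^u(x)=\<f(x),u\>_{L^2(\m)}$.

\begin{propo}\label{homog}
Let $\ep=n^{-1/2}$, and let $k=k_n$ be integers with $k/n\to t>0$. Let $w=w_n$ and $w'=w'_n$ be bounded in $\ell^2(\Gamma)$, with $\E(w)+\E(w')\lesssim\ep^2$. Then for all $u,v\in\mathcal S(\m)$,
\begin{align}\label{hom}
\<\PP_\ep^k(w'\otimes u),w\otimes v\>-\<P^kw',w\>\,\<{\rm e}^{tL}u,v\>\longrightarrow0 .
\end{align}
\end{propo}

\begin{proof}
Fix $\eta$ and put $\ell(\lambda)=\eta\lambda/(\lambda+\eta)$. Consider the Yosida approximations
$$\HH=\ell(1-\PP_\ep)=\eta\Big(1-\sum_g\kappa_\eta(g)U_g\Big),\qquad\ell(H)=\eta(1-\eta R_\eta).$$
As $k\to\infty$, $(1-\lambda)^k-{\rm e}^{-k\ell(\lambda)}\to0$ uniformly on $[0,1]$. Let $t_n=k/n$, and for $0\le r\le t_n$ set
$$f_r={\rm e}^{-nr\HH}(w'\otimes u),\qquad w_r={\rm e}^{-n(t_n-r)\ell(H)}w,\qquad v_r={\rm e}^{(t_n-r)L}v .$$
Up to $o(1)$, the left-hand side of \eqref{hom} is the integral over $[0,t_n]$ of
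\begin{align}\label{der}
\frac{\rm d}{{\rm d}r}\<f_r,w_r\otimes v_r\>={}&\frac{\eta}{\ep^2}\sum_{x,g}\kappa_\eta(g)\,w_r(x\bar g)\,\big\<f_r(x),T_\ep(\Theta(x,g))v_r-v_r\big\>\nonumber\\
&-\<f_r,w_r\otimes Lv_r\> .
\end{align}

We insert \eqref{taylor}. This produces the scalar functions
$$e_i=f_r^{X_i^\ep v_r},\qquad e'_l=f_r^{X_lv_r},\qquad e_{ij}=f_r^{X_iX_jv_r}.$$
The quantity $\<(1-\PP_\ep)f_r,f_r\>$ is non-increasing in $r$. So by \eqref{en1} and \eqref{en2}, these functions and $w_r$ have norm $O(1)$ and energy $O(\ep^2)$, with constants independent of $r$ and $\eta$. In particular they are almost harmonic for any choice of $r=r_n$. The limits below are therefore uniform in $r$.

By \eqref{dom}, the remainder in \eqref{taylor} contributes $O_\eta(\ep)$.

The first order term is $\eta^2\ep^{-1}\sum_i\sum_{x,y}R_\eta(x,y)\Psi_{\eta,i}(x,y)e_i(x)w_r(y)$. By Lemma \ref{anti}, its square is
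$$\lesssim\sum_i\eta^2\sum_{x,y}R_\eta(x,y)\,|\Psi_\eta(x,y)|^2\,W_i(x)W_i(y),$$
where $W_i=(e_i^2+w_r^2)^{1/2}$ is almost harmonic. We bound $|\Psi_\eta(x,y)|$ by $|\psi_\eta(x^{-1}y)|+C$ and apply Corollary \ref{aver}. The upper limit of the last expression is then $\lesssim\Delta_\eta+\eta$.

For the second layer, the kernel $\sum'\kappa_\eta(g)\Theta(x,g)^{(2)}$ is antisymmetric, because $\Theta(x\bar g,g^{-1})=-\Theta(x,g)$. By Lemma \ref{anti}, Jensen's inequality and \eqref{dom}, the terms containing $e_l'$ contribute $O_\eta(\ep)$.

What is left of \eqref{der} is
$$\frac12\sum_{i,j}\Big(\eta\sum_{x,g}\kappa_\eta(g)\,\theta_i(x,g)\theta_j(x,g)\,e_{ij}(x)\,w_r(x\bar g)-Q_{ij}\<e_{ij},w_r\>\Big).$$
Let us replace $\theta(x,g)$ by $\alpha_x\theta(e,g)$. By \eqref{defect1}, this changes $\theta_i\theta_j$ by $O(\eta^{-1/2}+\eta^{1/2}|\theta(x,g)|^2)$. By \eqref{Sig}, it changes the whole expression by $O(\eta^{1/2})$. Now Corollary \ref{aver} applies, and it turns the new expression into $\frac12\sum_{i,j}(Q_\eta-Q)_{ij}\<e_{ij},w_r\>+o(1)$.

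Altogether, the upper limit of the modulus of the left-hand side of \eqref{hom} is $\lesssim\Delta_\eta^{1/2}+\eta^{1/2}+|Q_\eta-Q|$. We let $\eta\to0$ and use Proposition \ref{small}.
\end{proof}

\subsection{The central limit theorem}

Let $\Q_n$ be the law of $n$ independent $\mu$-distributed steps $s_1,\dots,s_n$, conditioned on the event that $Z_n=s_1\cdots s_n$ belongs to $N$. Thus $\Q_n(Z_n=z)=q_n(z)/a_n$. We keep the notation $\ep=n^{-1/2}$.

\begin{theo}\label{CLT}
Under $\Q_n$, $\Lambda_\ep Z_n$ converges in law to $Y_1$.
\end{theo}

\begin{proof}
Put $x_i=\bar s_1\cdots\bar s_i$ and $\Theta_{i,j}=\Theta(x_i,s_{i+1}\cdots s_j)$. By \eqref{coc},
\begin{align}\label{three}
Z_n=\Theta_{0,j}\,\Theta_{j,n-j}\,\Theta_{n-j,n}.
\end{align}

We begin with a piece in the middle of the bridge. Let $i/n\to t_1$ and $j/n\to t_2$, where $0<t_1<t_2<1$. For $u,v\in C_0^\infty(\m)$,
$$\mathbb E_{\Q_n}\<T_\ep(\Theta_{i,j})u,v\>=a_n^{-1}\big\<\PP_\ep^{\,j-i}(P^{n-j}\one_e\otimes u),\,P^i\one_e\otimes v\big\> .$$
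By \eqref{sp}, Proposition \ref{homog} applies to $w=a_n^{-1/2}P^i\one_e$ and $w'=a_n^{-1/2}P^{n-j}\one_e$. So the right-hand side tends to $\<{\rm e}^{(t_2-t_1)L}u,v\>$. The functions $z\mapsto\int u(y*_\ep z)v(y)\,{\rm d}y$ converge uniformly as $\ep\to0$, and their limits are dense in $C_0(\m)$. Hence
\begin{align}\label{mid}
\Lambda_\ep\Theta_{i,j}\longrightarrow Y_{t_2-t_1}\quad\text{in law}.
\end{align}

We turn to the two ends. Fix a small $t>0$, and let $E=\{x;\,|x|>t^{1/4}\sqrt n\}$. For $tn\le j\le2tn$, \eqref{sp} gives
$$\Q_n(x_j\in E)=a_n^{-1}\<\one_EP^j\one_e,P^{n-j}\one_e\>=a_n^{-1}\<\one_EP^j\one_e,P^n\one_e\>+O(t^{\frac14}).$$
With $\eta=1/(tn)$, the average of $P^j(e,x)$ over these $j$ is $\lesssim\eta R_\eta(x)$. By Lemma \ref{agmon}, the average of the first term on the right is $\lesssim t^{-3/4}\exp(-ct^{-1/4})$. So for large $n$ we can choose $j=j_n\in[tn,2tn]$ with
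\begin{align}\label{near}
\Q_n(x_j\in E)\lesssim t^{\frac14}.
\end{align}
Passing to a subsequence, we may assume $j/n\to t'\in[t,2t]$.

The law $\Q_n$ is invariant under cyclic permutations of the steps. So $g=s_{j+1}\cdots s_{2j}$ has the law of $s_1\cdots s_j$. By \eqref{defect}, $\Theta_{0,j}$ has the law of
$$\Theta(e,g)=\alpha_{x_j}^{-1}\big(\Theta_{j,2j}\cdot\Omega(x_j,\bar g)^{-1}\big).$$
Here $\Lambda_\ep\Theta_{j,2j}\to Y_{t'}$ in law by \eqref{mid}. By \eqref{defect} and \eqref{near}, $\|\Lambda_\ep\Omega(x_j,\bar g)\|\lesssim t^{1/4}$ outside an event of probability $O(t^{1/4})$. Therefore $\Lambda_\ep\Theta_{0,j}$ tends to $0$ in probability, when $n\to\infty$ and then $t\to0$.

By time reversal, $\Theta_{n-j,n}^{-1}$ has the same law as $\Theta_{0,j}$. Finally $\Lambda_\ep\Theta_{j,n-j}\to Y_{1-2t'}$ in law. Since $*_\ep$ is jointly continuous up to $\ep=0$, we conclude from \eqref{three} by letting $t\to0$.
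\end{proof}

\subsection{The local limit theorem}

We can now finish the proof of Theorem \ref{t1}. Since $\Lambda_\ep Z_n\in\n$, we have $Y_1\in\n$. The vector $Y_1^{(1)}$ is Gaussian with covariance $Q$, so $Q$ is carried by $V_1\cap\n$. Thus $Y$ is a diffusion on the Carnot group $(\n,*_0)$.

Let $|U|$ denote Lebesgue measure on $\n$, and let $v_N$ be the covolume of $N$. For a bounded open set $U\subset\n$ with negligible boundary, tiling by translates of a bounded fundamental domain gives
\begin{align}\label{count}
\#\{z\in N;\ \Lambda_\ep z\in U\}\sim n^{\frac D2}\,|U|/v_N .
\end{align}
By Lemma \ref{nash}, $\Q_n(Z_n=z)\lesssim n^{-D/2}$. So Theorem \ref{CLT} implies $\mathbb P(Y_1\in U)\lesssim|U|$. This forces $Q$ to be non-degenerate on $V_1\cap\n$. By H\"ormander's theorem, $Y_t$ has a smooth density $\mathfrak h_t$ on $\n$, and $\mathfrak h_1(0)=\|\mathfrak h_{1/2}\|_2^2>0$.

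Take $U=\{z\in\n;\,\|z\|<\delta\}$. If $\Lambda_\ep z\in U$ and $n$ is large, Lemma \ref{nash} gives $q_n(z)=q_n(e)+O(\delta^2n^{-\beta})$. We sum over these $z$, and use \eqref{count} and Theorem \ref{CLT}:
$$\limsup_{n\to\infty}\Big|\frac{n^{D/2}q_n(e)}{a_n}-v_N\frac{\mathbb P(Y_1\in U)}{|U|}\Big|\lesssim\delta^2 .$$
Letting $\delta\to0$, we obtain
\begin{align}\label{diag}
q_n(e)\sim c\,n^{-\frac D2}a_n,\qquad c=v_N\,\mathfrak h_1(0)>0 .
\end{align}

Let $\varphi$ be a pointwise limit point of $q_n/q_n(e)$. It is non-negative and positive definite. By \eqref{diag} and Lemma \ref{nash}, $q*\varphi=\varphi*q=\varphi$, and $\varphi=1$ on $N$. A positive definite function with this last property is constant on the cosets of $N$, so $\varphi$ descends to $\Gamma$. Theorem \ref{uniq} then gives $\varphi(g)=\phi(\bar g)$. Hence $q_n(g)\sim\phi(\bar g)\,q_n(e)$.

The proof of Theorem \ref{uniq} also showed that $P^n(e,\bar g)\sim\phi(\bar g)\,a_n$. Combined with \eqref{diag}, this proves Theorem \ref{t1}. \qed

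\section{Extensions with an infinite action}\label{S6}

In this section we prove Theorem \ref{t2}. Let $\pi:N\to\Z^d$ be the projection onto the free part of $N/[N,N]$, so that $\alpha_x\in GL_d(\Z)$. We shall average $q_k$ over $N$ on the left and on the right. The two averages act in different directions as soon as $\|\alpha_x\|$ is large.

We first check that $\|\alpha_x\|$ is typically large. The unit vectors $w_k=a_{2k}^{-1/2}P^k\one_e$ are almost harmonic by \eqref{sp}. Let $\Gamma_0$ be the kernel of $\alpha$ modulo a prime $p$. By Corollary \ref{aver}, the mass of $w_k^2$ on each coset of $\Gamma_0$ tends to $[\Gamma:\Gamma_0]^{-1}$. This index is unbounded in $p$, because $\alpha(\Gamma)$ is infinite. So the mass of each level set of $\alpha$ tends to $0$. There are only finitely many integer matrices of bounded norm, and therefore
\begin{align}\label{escape}
\sum_xP^k(e,x)^2\,\|\alpha_x\|^{-1}=o(k^{-\frac32}).
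\end{align}

Fix $\delta>0$, let $r=\delta\sqrt k\ge1$ and $B=B(r)$, and define
$$Mf(g)=(\#B)^{-2}\sum_{z,z'\in B}f(zgz').$$
Both $\|q_k(z\,\cdot)-q_k\|^2$ and $\|q_k(\cdot\,z)-q_k\|^2$ are equal to $2(q_{2k}(e)-q_{2k}(z))$. So Lemma \ref{nash} gives
\begin{align}\label{M1}
\|Mq_k-q_k\|\lesssim\delta\,k^{-\frac\beta2}.
\end{align}

On the coset of $N$ above $x\in\Gamma$, $M$ is a doubly stochastic matrix. Let us estimate its entries. If $zgz'=g'$ with $z,z'\in B$, then $z$ is determined by $z'$. Moreover $|\pi(z')|\lesssim r$, and $\alpha_x\pi(z')$ is within distance $O(r)$ of $\pi(g'g^{-1})$. Some column of $\alpha_x$ has norm $\gtrsim\|\alpha_x\|$. Counting along the corresponding coordinate lines, we find $O(r^d(r^{-1}+\|\alpha_x\|^{-1}))$ possible values of $\pi(z')$. Each fibre of $\pi$ meets $B$ in at most $\#B(2r)/\#\pi(B)\lesssim r^{D-d}$ points. Hence
$$M(g,g')\lesssim r^{-D}\big(r^{-1}+\|\alpha_x\|^{-1}\big).$$

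The mass of $q_k$ on this coset is $P^k(e,x)$. We use $\|f\|_2^2\le\|f\|_\infty\|f\|_1$ on each coset, and then \eqref{escape}. For fixed $\delta$ this gives
$$\|Mq_k\|^2\lesssim r^{-D}\sum_xP^k(e,x)^2\big(r^{-1}+\|\alpha_x\|^{-1}\big)=o(k^{-\beta}).$$
With \eqref{M1}, we get $\limsup k^\beta q_{2k}(e)=\limsup k^\beta\|q_k\|^2\lesssim\delta^2$. Here $\delta$ is arbitrary, and $\sup_gq_n(g)=q_n(e)$ is non-increasing in $n$. Theorem \ref{t2} follows. \qed

\section{Some generalizations}\label{S7}

Hyperbolicity was used above to identify the limit. For direct products, the order of magnitude can be obtained without it. We apply the trace comparison method of Pittet and Saloff-Coste \cite{PS00} after the ground state transform.

\begin{theo}\label{t3}
Let $\Gamma$ be any finitely generated group, and let $N$ be a finitely generated nilpotent group of growth degree $D$. Let $\mu$ be an admissible aperiodic measure on $\Gamma\times N$ whose projection to $\Gamma$ satisfies $\bar\mu^{*2n}(e)\asymp\rho^{2n}n^{-b}$. Then
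$$\mu^{*2n}(e)\asymp\rho^{2n}\,n^{-b-\frac D2}.$$
\end{theo}

\begin{proof}
Replace $\mu$ by $\mu*\mu$. Let $\nu$ be an admissible measure on $N$ which is the square of a symmetric measure, and put $\mu'=\bar\mu\otimes\nu$. Denote by $q_n'$ and $\PG'$ the objects attached to $\mu'$. By \cite{HS93}, $q_n'(e)\asymp n^{-b-D/2}$.

The measures $\mu$ and $\mu'$ have the same projection, so \eqref{gs} and \eqref{gs2} hold for both with the same function $h$. Hence $c(1-\PG')\le1-\PG\le c^{-1}(1-\PG')$ for some $c>0$. Let $\tau(T)=\<T\one_e,\one_e\>$ be the trace of the group von Neumann algebra. It satisfies $\tau({\rm e}^{-T})\le\tau({\rm e}^{-T'})$ whenever $T\ge T'$. For $0\le\lambda\le1$, we have $\lambda^n\le{\rm e}^{-n(1-\lambda)}$ and ${\rm e}^{-2k(1-\lambda)}\le\lambda^k+{\rm e}^{-k}$. Taking $k=\lfloor cn/2\rfloor$, we get
$$q_n(e)\le\tau\big({\rm e}^{-n(1-\PG)}\big)\le\tau\big({\rm e}^{-cn(1-\PG')}\big)\le q_k'(e)+{\rm e}^{-k}.$$
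The same inequality holds with $q$ and $q'$ exchanged, and the theorem follows.
\end{proof}

\subsection{Examples}

Let $\mathsf H$ be the integer Heisenberg group, whose growth degree is $4$, and let $F_2$ be the free group on two generators.

\medskip

\noindent{\bf Example \ref{S7}.1 } For any non-elementary hyperbolic group $\Gamma$, the product $\Gamma\times\Z^d$ has the universal exponent $(3+d)/2$, and $\Gamma\times\mathsf H$ has the universal exponent $7/2$. Every central extension of $\Gamma$ by $\Z^d$, split or not, has the same exponent as $\Gamma\times\Z^d$. For instance, the preimage of a cocompact lattice of $SU(k,1)$ in the universal cover has the universal exponent $2$.

\medskip

\noindent{\bf Example \ref{S7}.2 } Let $N=\mathsf H\times\<t\>$ with $\<t\>\simeq\Z$, and let $z$ generate the centre of $\mathsf H$. Let one generator of $F_2$ act on $N$ by fixing $\mathsf H$ and sending $t$ to $tz$, and let the other act trivially. The image of $F_2$ in ${\rm Out}(N)$ is infinite, but its action on $H_1(N;\R)$ is trivial. So $N\rtimes F_2$ has the universal exponent $4$, like $N\times F_2$.

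\medskip

\noindent{\bf Example \ref{S7}.3 } Let $F_2$ act by the same formulas on the subgroup $\<t,z\>\simeq\Z^2$. Now $(F)$ fails. By Theorem \ref{t2}, every admissible aperiodic measure on $\Z^2\rtimes F_2$ satisfies $\mu^{*n}(e)=o(\rho^nn^{-5/2})$, whereas $\Z^2\times F_2$ has the exponent $5/2$. The same conclusion holds for $\Z^2\rtimes SL_2(\Z)$.

\end{document}
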